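# Strictly Δ-modular integer programs: feasibility for every Δ, optimization for prime powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time algorithm for the feasibility of strictly Δ-modular integer programs, for every fixed Δ. This was known for Δ ≤ 4. When Δ is a prime power, we also optimize exactly over objectives whose weights on the constraint rows are given in unary, and approximately over arbitrary objectives. Finally, we minimize a submodular function under a congruence constraint in strongly polynomial time for every fixed modulus. This was known for prime powers.

## 1. Introduction

Consider the integer program

$$\min\{c^\top x: Ax\le b,\ x\in\mathbb Z^n\},\tag{IP}$$

where $A$ and $b$ are integral and $A$ has rank $n$. The matrix $A$ is *Δ-modular* if its $n\times n$ minors have absolute value at most Δ. It is *strictly Δ-modular* if they lie in $\{0,\pm\Delta\}$. The central conjecture of the area, going back to Shevchenko [She], is that Δ-modular programs can be solved in polynomial time for fixed Δ.

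**Previous results.** For general Δ, Gribanov et al. [GKC+] obtain time $2^{O(k)}\Delta^2$, up to polynomial factors, for $k$ equations in standard form. The conjecture asks that the exponential dependence on the number of constraints be removed. It holds for Δ ≤ 2 by Artmann, Weismantel and Zenklusen [AWZ], and for some special matrices [FJWY, AFJ+]. It is open for every Δ ≥ 3; see [FGH+].

The algorithm for Δ = 2 works by solving the strictly modular case. Strictly Δ-modular programs are equivalent to totally unimodular (TU) programs with one constraint in an abelian group of order Δ [NNSZ]. Their polynomial solvability is conjectured separately in [NNSZ]. Randomized feasibility algorithms are due to Nägele, Santiago and Zenklusen for Δ = 3 [NSaZ], and to Nägele, Nöbel, Santiago and Zenklusen for Δ = 4 [NNSZ]. To our knowledge, feasibility was open for every Δ ≥ 5, and optimization was open for every Δ ≥ 3, even for unary objectives.

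**New results.** Our randomized algorithms never return an infeasible point, and they fail with exponentially small probability.

**Theorem 1.** For every fixed Δ, a randomized polynomial-time algorithm finds a feasible solution of a strictly Δ-modular program or reports that none exists.

**Theorem 2.** Let Δ be a fixed prime power and let $A$ be strictly Δ-modular.

- (a) If $c=A^\top w$ for a given integer vector $w$, then (IP) can be solved in randomized time polynomial in the input size and $\|w\|_\infty$.
- (b) Let $c$ be arbitrary, let the optimum OPT be finite, and let LP be the value of the relaxation. A feasible $x$ with $c^\top x\le \mathrm{OPT}+\varepsilon(\mathrm{OPT}-\mathrm{LP})$ can be found in randomized time polynomial in the input size and $1/\varepsilon$.

The same proofs apply to TU programs with a group constraint, with $\|c\|_\infty$ in place of $\|w\|_\infty$.

A *ring family* is a family of sets closed under union and intersection, given by its usual compact representation.

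**Theorem 3.** Fix a finite abelian group $G$. Given a submodular function $F$ on a ring family $\mathcal D\subseteq 2^N$, a map $\gamma:N\to G$ and $r\in G$, one can minimize $F(X)$ subject to $\sum_{e\in X}\gamma(e)=r$ in deterministic strongly polynomial oracle time.

Nägele, Sudakov and Zenklusen [NSuZ] proved this for prime-power moduli and left composite moduli open. Theorem 3 covers congruence-constrained minimum cuts in directed and undirected graphs. For undirected cuts and general fixed moduli, a randomized approximation scheme was known [NZ].

The main new tool for Theorem 1 is the following. A *packing* is a family of vertex-disjoint directed cycles.

**Theorem 4.** For every finite abelian group $G$ and every $k$ there is a constant $z(G,k)$ with the following property. Let $D$ be a digraph with arc labels in $G$, and let $S\subseteq V(D)$. Then either at most $z(G,k)$ vertices meet all directed cycles that meet $S$, or some packing has total label zero and contains at least $k$ vertices of $S$.

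**What remains open.** We do not prove the full conjecture. In the strictly modular case, exact optimization of binary-encoded objectives remains open, as does optimization when Δ is not a prime power. The exponents of our running times grow with Δ or $|G|$.

**Outline.** Like [AWZ, NSaZ, NNSZ], we use Seymour's decomposition. We keep each solved part as a table, without trying to replace it by a small TU system. This leaves a potential problem and a flow problem with *nonlinear* local residues. For prime powers, the nonlinear constraint is a polynomial of bounded degree. For general groups, Theorem 4 shows that either the group can be replaced by a proper quotient, or a bounded number of guesses makes all residues in the flow problem affine.

Throughout, $G$ is a fixed abelian group of order $m$. We often use the *zero-sum principle*: any $m$ elements of $G$ contain a nonempty subfamily with sum zero.

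## 2. Reduction to two problems on graphs

### 2.1 Regular lattices

A *regular lattice* $L\subseteq\mathbb Z^E$ is the integer kernel of a TU matrix. Its *circuits* are its primitive nonzero vectors of minimal support. Circuits have entries in $\{0,\pm1\}$. Every vector of $L$ has a *conformal decomposition*: it is a sum of circuits, each of which agrees with it in sign on the support of that circuit.

For a homomorphism $\gamma:\mathbb Z^E\to G$, consider

$$\min\{c^\top x: x\in L,\ \ell\le x\le u,\ \gamma(x)=r\}.\tag{P}$$

**Proposition 5.** Let $\ell,u,c$ be integral, with $-m\le\ell\le u\le m$. If $c=0$ or $m$ is a prime power, then (P) can be solved in randomized time polynomial in the input size and $\|c\|_\infty$.

*Proof of Theorems 1 and 2 from Proposition 5.* The reduction and the proximity argument are standard [NSaZ, NNSZ]. Let $H$ be a nonsingular $n\times n$ submatrix of $A$. Then $AH^{-1}$ is TU and contains an identity matrix, so $L=AH^{-1}\mathbb Z^n$ is regular. The group $G=\mathbb Z^n/H\mathbb Z^n$ has order Δ. Let $\gamma(y)$ be the class of the subvector of $y$ indexed by the rows of $H$. Under $y=Ax$, the constraints of (IP) become $y\in L$, $y\le b$, $\gamma(y)=0$.

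If the relaxation is infeasible we stop, and if it is unbounded it suffices to test feasibility. Otherwise let $y^0$ be an optimal vertex, which is integral. For an optimal $y$, decompose $y-y^0$ conformally. Each circuit has nonnegative cost, so we may discard subfamilies of residue zero until fewer than $m$ circuits remain. Hence we may impose $\|y-y^0\|_\infty\le m$. Translating by $y^0$ gives (P), which proves Theorems 1 and 2(a).

For 2(b), duality gives $w\ge0$, supported on rows tight at $y^0$, with $c^\top x-\mathrm{LP}=w^\top(b-y)$. On these rows the slacks lie in $\{0,\dots,m\}$. Guess the largest weight $W$ of a row with positive slack in an optimal solution, taking $W=0$ if there is none. Force the slack of every heavier row to be zero. If $W>0$, round the other weights down to multiples of $\varepsilon W/(m|E|)$. The rounding error is at most $\varepsilon W\le\varepsilon(\mathrm{OPT}-\mathrm{LP})$. ∎

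### 2.2 Seymour's decomposition

We use the following form of Seymour's theorem [Sey]. The decomposition algorithm is Truemper's [Tru], and the tree form is due to Dinitz and Kortsarz [DK]. The last clause of (4) is the constructive refinement of Aprile and Fiorini [AF].

**Decomposition theorem.** For a regular lattice $L\subseteq\mathbb Z^E$, one can compute in polynomial time a rooted tree with regular lattices $L_v\subseteq\mathbb Z^{E_v}$ at its nodes such that the following hold.

1. Each element of $E$ lies in exactly one $E_v$. Every other element lies in exactly two of these sets, belonging to a node $v$ and its parent. Their intersection $T_v$ has 0, 1 or 3 elements, and $T_{\rm root}=\emptyset$.
2. Let $E^v$ be the set of elements of $E$ in the subtree of $v$. Take the vectors whose restriction to $E_{v'}$ lies in $L_{v'}$ for every $v'$ in that subtree, and let $L^v$ be their projection to $E^v\cup T_v$. Then $L^v$ is regular, and $L^{\rm root}=L$.
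3. If $|T_v|=1$, then $\mathbf 1_{T_v}\notin L^v$. If $|T_v|=3$, then $\mathbf 1_{T_v}$ is a circuit of $L^v$, of $L_v$, and of the parent's lattice.
4. Each $L_v$ has at most ten coordinates, or is the lattice of circulations of a digraph, or is the lattice of potential differences of a digraph. In the last case, every three-element set $T_{v'}\subseteq E_v$ is the set of arcs at a vertex.

The cited statements concern matroids. To obtain the signed version, choose regular representations of the pieces and flip coordinates so that each shared triangle has circuit $\mathbf 1$. The glued lattices are regular because 1-, 2- and 3-sums preserve total unimodularity [Sch1, §19.4]. Regular representations are unique up to signs of coordinates, so further flips make the root lattice equal to $L$.

### 2.3 Items

An *item* is a finite set of *states* in an abelian group, together with three additive maps: a *boundary* $\partial$, a *residue* $\gamma$, and a *cost* $c$.

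- An element $e\in E$ gives an item with states $\ell_e,\dots,u_e$ and $\partial x=x$.
- A node $v$ gives an item whose states are the vectors of $L^v$ that obey the bounds on $E^v$. The boundary is the restriction to $T_v$. If $|T_v|=3$, states and boundaries are taken modulo $\mathbf 1_{T_v}$.

Represent a three-coordinate boundary $\delta$ by the vector whose median entry is zero. The *steps* of a boundary $\delta$ are $|\delta_t|$ copies of $\operatorname{sign}(\delta_t)\mathbf 1_t$, for each coordinate $t$.

**Lemma 6.** For any two states $x,x'$ of an item, we can write $x'-x=d_1+\dots+d_s$ so that $x+\sum_{j\in J}d_j$ is a state for every $J$, and the nonzero $\partial d_j$ are exactly the steps of $\partial x'-\partial x$.

In particular, if $\delta$ is a sum of some of these steps, there are states $y,y'$ with

$$y+y'=x+x',\qquad \partial y=\partial x+\delta.\tag{1}$$

*Proof.* Use a conformal decomposition of $x'-x$. Only $|T_v|=3$ needs an argument. Choose the representative whose restriction to $T_v$ is $(p,0,-q)$ with $p,q\ge0$, after permuting coordinates. We must exclude a circuit $d$ with restriction $(1,0,-1)$.

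The vector $d+\mathbf 1_{T_v}$ would have restriction $(2,1,0)$. Its conformal decomposition would contain a circuit with restriction $(1,0,0)$. The support of that circuit would be a proper subset of the support of $d$, which is impossible. ∎

The *table* of an item stores a cheapest state for each attainable pair of boundary and residue. Tables have polynomial size. Indeed, by property (3), every circuit in a conformal decomposition of a normalized state meets $E^v$. So the boundary of a state has at most $m|E|$ steps.

We compute the tables from the leaves upward. For an entry of the table of $v$, we combine the items of the children, the items of $E\cap E_v$, and a one-state item prescribing the boundary on $T_v$. Their boundaries must together form a vector of $L_v$.

Once all boundaries are chosen, a dynamic program over the items finds the cheapest way to attain each total residue. Nodes with at most ten coordinates can therefore be handled by enumeration. The other nodes give two problems on a vertex set $V$. In both, we choose one state $x_i$ per item, require $\sum_i\gamma(x_i)=r$, and minimize $\sum_i c(x_i)$.

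**Flow problem.** Each item has at most three *terminals* in $V$, the ends of its arcs. Its boundary is read as a vector of net outflows, supported on the terminals and summing to zero. We require $\sum_i\partial x_i=0$. The steps of $\delta$ are the terms of its unique decomposition, without cancellation, into vectors $\mathbf 1_a-\mathbf 1_b$.

**Potential problem.** Each item has a list of at most three terminals: the ends of its arc, or the three neighbours of the vertex in (4). Its boundary is read as an integer vector on this list, modulo constants. We require some $\pi\in\mathbb Z^V$ to induce all the boundaries. The steps of $\delta$ are the nonconstant indicator vectors $\mathbf 1_{\{\delta\ge j\}}$, $j\in\mathbb Z$.

To prove Proposition 5, it suffices to solve these two problems for items that satisfy Lemma 6 and are given by tables, with boundaries and costs in unary. There are polynomially many calls, so their failure probabilities can be made negligible by repetition.

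To *fix* an item means to replace it by one state from its table. We can try all ways of fixing a bounded number of items. We write $f_i(\alpha)$ for the least cost of a state of item $i$ with boundary $\alpha$, and set $f_i(\alpha)=\infty$ if there is none.

### 2.4 A simplification for prime powers

For each item $i$ and attainable boundary $\alpha$, choose a *default* state of cost $f_i(\alpha)$. Let $\rho_i(\alpha)$ be its residue.

Some optimal solution has fewer than $m$ non-default states. Otherwise the zero-sum principle lets us reset some of them to their defaults, keeping the total residue and not raising the cost. After trying all ways to fix these items, it remains to choose compatible boundaries $\alpha_i$ that solve

$$\min\sum_i f_i(\alpha_i)\quad\text{subject to}\quad\sum_i\rho_i(\alpha_i)=r.\tag{2}$$

**Lemma 7.** If $m$ is a power of the prime $p$, the $\mathbb F_p$-valued indicator $Q$ of the constraint in (2) is an explicit sum of functions, each depending on fewer than $m$ of the $\alpha_i$.

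*Proof.* The augmentation ideal $I$ of the group algebra $\mathbb F_p[G]$ is nilpotent and has dimension $m-1$, so $I^m=0$. Write the group element $\rho_i(\alpha_i)$ as $1+\nu_i$ with $\nu_i\in I$. Then $Q$ is the coefficient of $r$ in

$$\prod_i(1+\nu_i)=\sum_{|J|<m}\ \prod_{i\in J}\nu_i.\qquad∎$$

## 3. The potential problem

After shifting $\pi$ on each connected component, we may assume $0\le\pi\le B$ for a polynomially bounded $B$. Identify $\pi$ with the set $\{(v,j):1\le j\le\pi(v)\}$. Let $\mathcal D$ consist of those $\pi$ for which $F(\pi)=\sum_i f_i(\pi)$ is finite.

On the terminals of any item, $(\pi\vee\pi')-\pi$ is a sum of steps of $\pi'-\pi$. By (1), $\mathcal D$ is a ring family and $F$ is submodular. The least member of $\mathcal D$ above a given vector, if there is one, is found by repeatedly raising the terminals of an item to their least admissible values. This gives a compact representation of $\mathcal D$.

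### 3.1 Feasibility for every group

We extend the lattice argument of [NNSZ] by a Ramsey argument for low-degree polynomials, as in [BBR].

Let $X$ be a minimal member of $\mathcal D$ that extends to a solution. Let $X\setminus Y_1,\dots,X\setminus Y_t$ be its maximal proper subsets in $\mathcal D$. The sets $Y_j$ are disjoint, and removing any union of them from $X$ leaves a member of $\mathcal D$. If we pick one element from each $Y_j$, then $X$ is the least member of $\mathcal D$ containing these elements. So $X$ is found by enumeration once we bound $t$ in terms of $m$.

Each $Y_j$ that changes $\pi(v)$ contains $(v,\pi(v))$. Hence each item is affected by at most three of the $Y_j$. For every item and attainable boundary choose a state, using the states of our solution at $X$. Removing $\bigcup_{j\in J}Y_j$ then changes the total residue by

$$\sum_{K\subseteq J,\ 1\le|K|\le3}a_K$$

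for some coefficients $a_K\in G$.

If $t$ is large, Ramsey's theorem gives a set $J$ of size $6m$ within which $a_K$ depends only on $|K|$. The change is then zero, because $m$ divides $\binom{6m}{k}$ for $k=1,2,3$. This contradicts the minimality of $X$.

### 3.2 Optimization for prime powers

We use the enumeration scheme of [GR, NSuZ]. Let $F$ be submodular on a ring family $\mathcal D\subseteq2^N$, and write $[P,P']=\{X\in\mathcal D:P\subseteq X\subseteq P'\}$.

> **Enum($d$).** For all $P,P'\subseteq N$ of size at most $d$, compute the least minimizer of $F$ on $[P,N\setminus P']$. Return the best one that satisfies the side constraint.

For fixed $d$ this takes strongly polynomial oracle time [Sch2, Chapters 45 and 49].

In the analysis we may assume that $F$ is injective. Adding a small generic positive modular function achieves this, and it turns least minimizers into unique minimizers. Let $X^*$ be the constrained optimum. Enum($d$) finds it if there are $P,P'$ of size at most $d$ such that

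$$X^*\text{ minimizes }F\text{ on }[P,X^*]\text{ and on }[X^*,N\setminus P'].\tag{3}$$

Indeed, every $X\in[P,N\setminus P']$ then satisfies $F(X)\ge F(X\cap X^*)+F(X\cup X^*)-F(X^*)\ge F(X^*)$.

The next lemma is a polynomial version of the argument in [NSuZ]; see also [BGG].

**Lemma 8.** Suppose the side constraint is $Q(\mathbf 1_X)\ne0$ for a polynomial $Q$ of degree at most $d$ over a field. Then (3) holds.

*Proof.* For $P\subseteq X^*$, let $\operatorname{cl}(P)$ minimize $F$ on $[P,X^*]$, and call such sets closed. If $X$ is closed and $P\subseteq X$, then $F(X\cup\operatorname{cl}(P))\ge F(X)$. By submodularity, $F(X\cap\operatorname{cl}(P))\le F(\operatorname{cl}(P))$, and hence $\operatorname{cl}(P)\subseteq X$.

On closed sets, the monomial with support $P$ therefore equals the indicator of $\operatorname{cl}(P)\subseteq X$ if $P\subseteq X^*$, and it vanishes otherwise. The indicators of $C\subseteq X$, for distinct closed sets $C$, are linearly independent.

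Every closed set other than $X^*$ is cheaper than $X^*$, so $Q$ vanishes on it. Thus, on closed sets, $Q$ is a nonzero multiple of the indicator of $X^*\subseteq X$. Some monomial of $Q$ must therefore have $\operatorname{cl}(P)=X^*$. This gives $P$, and complementing all sets gives $P'$. ∎

By Lemma 7, the indicator of the constraint in (2) is a sum of functions of at most $3m$ potentials each. A function of one potential is affine in the indicators of the elements $(v,j)$. So Lemma 8 applies with $d=3m$.

## 4. The flow problem

### 4.1 Representing costs by a network

By (1), each $f_i$ is M-convex: whenever $\alpha_a<\alpha'_a$, there is a terminal $b$ with $\alpha_b>\alpha'_b$ and

$$f_i(\alpha)+f_i(\alpha')\ge f_i(\alpha+\mathbf 1_a-\mathbf 1_b)+f_i(\alpha'-\mathbf 1_a+\mathbf 1_b).$$

Add private dummy terminals so that every item has exactly three. Let $\Omega$ be the sum, over the items, of the largest finite value of $|f_i|$. Replace $f_i$ by

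$$\alpha\mapsto\min_\beta\big(f_i(\beta)+(\Omega+1)\|\alpha-\beta\|_1\big).$$

This function is finite on all integer vectors with sum zero. It is M-convex, since infimal convolution preserves M-convexity [Mur, Chapter 6]. It agrees with $f_i$ on the old domain. A choice of boundaries stays in the old domains exactly when its total cost is at most $\Omega$.

Write a boundary as a fixed offset plus $(y,s,-y-s)$, and let $g(y,s)$ be its cost. Choose the offset and a polynomially bounded $k$ so that the old domain lies in the triangle $y,s\ge0$, $y+s\le k$. The next lemma is a version of the known correspondence between hives and planar networks (compare [APS]). We give a direct proof.

**Lemma 9.** There is a network with sources $a,b$, sink $z$, and $O(k^2)$ inner vertices of capacity one, with the following property. For $Y,S\ge0$ with $Y+S\le k$, the cheapest integral flow sending $Y$ units from $a$ and $S$ units from $b$ costs $g(Y,S)-g(0,0)$. No other pairs $(Y,S)$ are feasible.

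*Proof.* Put $q(y,s)=g(y,s)-g(y-1,s)$ and $p(y,s)=g(y,s)-g(y,s-1)$. M-convexity gives

$$\delta(y,s):=q(y,s)-q(y,s-1)=p(y,s)-p(y-1,s)\ge0,$$

$$q(y,s)\le q(y+1,s-1),\qquad p(y,s-1)\le p(y-1,s).$$

In particular, $p(y,s)$ is nondecreasing in $s$.

The inner vertices are the pairs $(y,s)$ with $y,s\ge0$ and $1\le y+s\le k$. We call $y$ the row. The arcs are:

- $a\to(y,0)$ of cost $q(y,0)$;
- horizontal arcs $(y,s-1)\to(y,s)$ of cost $\delta(y,s)$, for $y\ge1$;
- diagonal arcs $(y+1,s-1)\to(y,s)$ of cost 0;
- $b\to(0,s)$ of cost $p(0,s)$, and $(0,s)\to z$ of cost 0.

At most $k$ units can reach $z$.

*Upper bound.* Route the units from $b$ through $(0,1),\dots,(0,S)$. Route the $y$-th unit from $a$ along row $y$ to $(y,S)$, and then diagonally. The total cost is $\sum_{s=1}^Sp(0,s)+\sum_{y=1}^Yq(y,S)=g(Y,S)-g(0,0)$.

*Lower bound.* For $y\ge1$, every path from $a$ to $(y,s)$ costs at least $q(y,s)$, with equality for the path along row $y$. Suppose $(y,0)$ is unused although some path starts in a higher row. Take the first used vertex of row $y$, and reroute its path to reach it along row $y$. This does not raise the cost. So we may assume that the paths from $a$ start in rows $1,\dots,Y$.

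Put a token on each vertex $(0,s)$ entered from $b$. We move the tokens up row by row, maintaining that the diagonal arc into a token's vertex is unused. For $y=1,\dots,Y$, a token at $(y-1,s)$ moves as follows.

- If $(y,s-1)$ is used, its path continues horizontally. Move the token to $(y,s)$. Its value of $p$ increases by the cost of that horizontal arc.
- If $(y,s-1)$ is unused, then $s\ge2$. Move the token there. Its value of $p$ does not increase.

Tokens never collide, and no arc is charged twice. They end at $S$ distinct vertices $(Y,s)$ with $s\ge1$. Hence the horizontal arcs and the arcs from $b$ together cost at least $\sum_{s=1}^Sp(Y,s)=g(Y,S)-g(Y,0)$. The arcs from $a$ cost $g(Y,0)-g(0,0)$. ∎

### 4.2 Determinants

A map from boundaries to $G$ is *affine* if it is a constant plus a homomorphism.

**Lemma 10.** The flow version of (2) can be solved in randomized polynomial time if (a) $m$ is a prime power, or (b) every $\rho_i$ is affine.

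*Proof.* We adapt the determinant method for exact matching [CGM]. Replace each item by its network, and extend $\rho_i$ to the whole triangle, affinely in case (b). After splitting the inner vertices, we have unit-capacity arcs and prescribed net outflows $\beta(v)$, which come from the offsets.

Form a bipartite graph with one node per arc on one side, and $\deg^-(v)+\beta(v)$ copies of each vertex $v$ on the other. If one of these numbers is negative, there is no flow. Join each arc to all copies of its two ends, and call it used if it is matched to its tail. The perfect matchings then describe exactly the feasible flows.

Give each matching edge $e$ its own variable $\xi_e$. If $e$ makes an arc used, multiply $\xi_e$ by $t$ raised to the cost of that arc. The determinant of the resulting matrix is $\sum_M\pm\xi^Mt^{\operatorname{cost}(M)}$, summed over perfect matchings. We want to evaluate

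$$\Psi=\sum_M\pm Q(M)\,\xi^Mt^{\operatorname{cost}(M)}$$

at a given $\xi$, where $Q$ is the indicator of the residue constraint. We may attach a bounded number of extra marker variables to arcs, and recover all coefficients in these and in $t$ by interpolation.

(a) Work in characteristic $p$, and expand $Q$ by Lemma 7. For each summand, use two markers for each of its fewer than $m$ items, recording that item's $Y$ and $S$. Weight the coefficients by the summand, and add the results.

(b) Up to a constant, the residue is a sum of labels on the used arcs that leave the sources of the networks. Use one marker per element of $G$, and keep the coefficients with the correct total.

Distinct matchings have distinct monomials $\xi^M$. By the Schwartz–Zippel lemma, a random $\xi$ in a large enough finite field reveals the lowest power of $t$ in $\Psi$ with high probability. This gives the optimum. Deleting edges one at a time recovers an optimal matching. ∎

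Part (a) completes the prime-power case of Proposition 5.

### 4.3 Feasibility for every group

We use Theorem 4, which is proved in Section 5.

First arrange that each vertex is a terminal of at most three items. To do so, replace each vertex by a path of copies, one for each of its items. Join consecutive copies by new items that have residue zero and allow any flow in a sufficiently large interval.

Let $R_i(\alpha)$ be the set of residues of the states of item $i$ with boundary $\alpha$. Call $i$ *flexible* at $\alpha$ if $|R_i(\alpha)|\ge2$. The algorithm is recursive in $|G|$ and has two branches.

**Branch 1.** Try every $g\ne0$ and every way to fix $m$ items to states that each have a *partner*: a state with the same boundary and residue greater by $g$. Solve the remaining problem recursively over $G/\langle g\rangle$. Any solution can be repaired to a solution over $G$ by switching some of the fixed states to their partners.

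**Branch 2.** Try every way to fix at most $m^2+3z(G,3m^2)$ items. For each item $i$, compute the set $\Pi_i$ of boundaries it can take when the residue constraint is ignored. This needs only minimum-cost flows in the network above. Test whether every item has an affine map $\rho_i$ with $\rho_i(\alpha)\in R_i(\alpha)$ for all $\alpha\in\Pi_i$; there are at most $m^3$ candidates per item. If so, apply Lemma 10(b).

Both branches return only valid solutions, and the total running time is polynomial. We show that one of them succeeds whenever a solution exists.

Suppose some solution has at least $m^2$ flexible items. Then $m$ of its states have partners for the same $g$, so Branch 1 succeeds. From now on, assume that no solution has this many flexible items. Take any solution $(x_i)$, with boundaries $\alpha_i$.

For an item $i$ that is not flexible at $\alpha_i$, and terminals $a,b$ of $i$, put

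$$\Lambda_i(a,b)=R_i(\alpha_i+\mathbf 1_a-\mathbf 1_b)-\gamma(x_i).$$

Then $\Lambda_i(a,a)=\{0\}$, and

$$\Lambda_i(a,b)+\Lambda_i(b,b')\subseteq\Lambda_i(a,b').\tag{4}$$

To prove (4), we may assume $b\ne a,b'$. Apply (1) to two states representing the summands, with $\delta=\mathbf 1_b-\mathbf 1_a$. One resulting state has boundary $\alpha_i$, so it has residue $\gamma(x_i)$. The other state witnesses the inclusion.

Call $(i,a,b)$ a *move* if $a\ne b$ and $\Lambda_i(a,b)\ne\emptyset$. Label it by any element of that set. Call the move *special* if $|\Lambda_i(a,b)|\ge2$. Let $D$ be the digraph on $V$ with one subdivided arc from $a$ to $b$ for each move, carrying that label. Let $S$ be the set of subdividing vertices of the special moves.

**Claim.** No packing in $D$ with total label zero contains $3m^2$ vertices of $S$.

Suppose such a packing exists. An item has at most three terminals, so its moves in the packing form a single path or cycle. By (4), they can be carried out together by one change of state, and the residue changes by the sum of their labels. Doing this for all items gives another solution. By (4) again, each item that made a special move is flexible at its new boundary. There are at least $m^2$ such items, contrary to our assumption. This proves the claim.

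By Theorem 4, a set $Z$ of at most $z(G,3m^2)$ vertices meets every directed cycle through a special move. We may take $Z\subseteq V$. Fix to $x_i$ all items that are flexible at $\alpha_i$ or have a terminal in $Z$. This is one of the choices in Branch 2.

For each unfixed item $i$, there is a map $\theta_i$ from its terminals to $G$ such that every non-special move $(i,a,b)$ has label $\theta_i(a)-\theta_i(b)$. For this, the labels need only be consistent on opposite pairs, directed triangles and transitive triangles. All three cases follow from (4).

Now let $(x_i')$ be any choice of states that agrees on the fixed items and has $\sum_i\partial x_i'=0$. Decompose every $x_i'-x_i$ by Lemma 6. A piece with boundary zero has residue zero, because its item is not flexible at $\alpha_i$. The other pieces give a multiset of moves that forms a circulation avoiding $Z$. Each of these moves lies on a directed cycle avoiding $Z$, so none is special. Consequently

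$$\gamma(x_i')=\gamma(x_i)+\sum_a(\partial x_i'-\alpha_i)_a\,\theta_i(a).$$

Thus $R_i$ is single-valued and affine on $\Pi_i$, and Branch 2 succeeds. This proves Proposition 5, given Theorem 4. ∎

*Remark.* Theorem 1 uses randomness only in Lemma 10(b), which reduces to exact-weight bipartite matching with polynomially bounded weights. Du [Du] has announced a deterministic algorithm for bipartite exact matching, which would make Theorem 1 deterministic. We do not rely on it.

## 5. Proof of Theorem 4

Assume $k\ge1$, and put $t=km$ and $M=mt$. We first treat a special configuration.

**Lemma 11.** Let $s_1,\dots,s_t$ be vertices of a $G$-labelled digraph. Suppose each $s_i$ lies on $M$ directed cycles, its *petals*, which are disjoint apart from $s_i$ and avoid every other $s_j$. Then some packing of total label zero contains at least $k$ of the $s_i$.

Petals of different vertices may intersect arbitrarily.

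*Proof.* Keep only the petals, and subdivide every arc, giving its label to one half. Let $W$ be the set of vertices other than the $s_i$. Give each arc $e$ a variable $\xi_e$. For a character $\chi$ of $G$, let $A^\chi$ be the adjacency matrix with weights $\xi_e\chi(\operatorname{label}(e))$. Write $u_i,v_i\in\mathbb C^M$ for the variables on the arcs leaving and entering $s_i$.

Put $c_\chi=\det(I+A^\chi_{WW})$. For $J\subseteq[t]$, the cycle expansion of a determinant and the Schur complement formula give

$$\sum_{\mathcal C}\pm\xi^{\mathcal C}\chi(\operatorname{label}(\mathcal C))=c_\chi\det\big(u_i^\top K^\chi_{ij}v_j\big)_{i,j\in J}.\tag{5}$$

The sum is over packings that contain $s_i$ exactly when $i\in J$. The matrix $K_{ij}^\chi$ is the submatrix of $-(I+A_{WW}^\chi)^{-1}$ indexed by the out-neighbours of $s_i$ and the in-neighbours of $s_j$, with rows and columns scaled by roots of unity. Summing (5) over all $\chi$ cancels every packing with nonzero label.

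Fix generic complex values for the variables inside $W$. Then every $c_\chi$ is nonzero, and so is $\sum_\chi c_\chi$, because these polynomials have nonzero constant terms. Every $K_{ii}^\chi$ is also invertible. To see this, set the variables on the petals of $s_i$ to one and all others to zero. This makes $K_{ii}^\chi$ diagonal with nonzero diagonal entries.

We now make all the matrices in (5) triangular at once. Choose $v_i,u_i$ for $i=1,\dots,t$ in turn. The vectors $K_{ij}^\chi v_j$, over all $j<i$ and all $\chi$, span a space $U_i$ of dimension less than $M$. Choose $v_i$ so that $K_{ii}^\chi v_i\notin U_i$ for every $\chi$. Then choose $u_i$ annihilating $U_i$ but none of these $m$ vectors. Both choices only have to avoid finitely many proper subspaces.

The right side of (5) is now $c_\chi\prod_{i\in J}d_i^\chi$, where $d_i^\chi=u_i^\top K_{ii}^\chi v_i\ne0$. If the lemma fails, then

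$$\sum_\chi c_\chi\prod_{i\in J}d_i^\chi=0\qquad\text{whenever }|J|\ge k.\tag{6}$$

Split $[t]$ into $m$ blocks of size $k$. Let $b_j\in(\mathbb C^*)^m$ be the coordinatewise product of the vectors $d_i$ in block $j$. Let $V_j$ be the span of the products over nonempty subsets of $b_1,\dots,b_j$, with $V_0=0$.

By (6), each $V_j$ lies in the hyperplane $\sum_\chi c_\chi y_\chi=0$. This hyperplane does not contain $\mathbf 1$. Since $V_j\supseteq b_j\cdot(V_{j-1}+\mathbb C\mathbf 1)$, we get $\dim V_j\ge\dim V_{j-1}+1$. Hence $\dim V_m\ge m$, which is impossible inside a hyperplane of $\mathbb C^m$. ∎

*Proof of Theorem 4.* We use a theorem of Kakimura and Kawarabayashi [KK]. For every $N$, either a set of size bounded in terms of $N$ meets all directed cycles that meet $S$, or there are $N$ such cycles with each vertex in at most five of them. (Five can be replaced by two [KKKK].)

Take $N$ large and assume the second alternative. If $km$ of the cycles are pairwise disjoint, split them into $k$ groups of size $m$ and apply the zero-sum principle to each group. This gives the required packing. Otherwise, Ramsey's theorem gives pairwise intersecting cycles $C_1,\dots,C_{N'}$, with $N'$ as large as we wish. Below, "cycle" refers to a member of this family. Choose $s_i\in C_i\cap S$, and set

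$$L_1=16M,\qquad h=2L_1+15,\qquad L_2=th+2L_1.$$

*Stems.* Let $O_i$ be the shortest segment of $C_i$ that starts just after $s_i$ and meets at least $L_1$ cycles. Let $I_i$ be the shortest such segment that ends just before $s_i$. By minimality, each meets at most $L_1+5$ cycles. Since $C_i$ meets all $N'>h$ cycles, both segments exist and $P_i=I_is_iO_i$ is a path. This *stem* meets at most $h$ cycles.

*Arms.* For each of $L_1$ cycles meeting $O_i$, start at a vertex of $O_i$ and follow that cycle forward until at least $L_2$ cycles have been met. Call these segments the *out-arms* of $i$. Define $L_1$ *in-arms* by following cycles backward from $I_i$.

The stem and arms of $i$ meet at most $h+2L_1(L_2+5)$ cycles, a bound independent of $N'$. So, for large $N'$, we can select $t$ indices such that $C_j$ avoids the stem and arms of $i$ whenever $i\ne j$ are both selected. In particular, the selected stems are disjoint. Call a cycle *clean* if it avoids all selected stems. At most $th$ cycles are not clean.

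*Petals.* Fix a selected $i$. By the choice of $L_2$, we can assign distinct clean cycles to its $2L_1$ arms so that each cycle meets its arm. Pair the out-arms with the in-arms. Any two clean cycles intersect, so each pair gives a directed walk from $O_i$ to $I_i$: along the out-arm, through the two clean cycles, and along the in-arm.

These $16M$ walks avoid the other selected stems. Each vertex lies on at most 15 of them, since it lies on at most five out-arms, five in-arms and five clean cycles. So deleting $s_i$ and any $M-1$ other vertices leaves one walk intact. By Menger's theorem, there are $M$ disjoint directed paths from $O_i$ to $I_i$ whose interiors avoid all selected stems.

Keep only the selected stems and these paths. A directed cycle of this subgraph that meets $P_i$ must enter in $I_i$, pass through $s_i$, and leave from $O_i$. Contract each $P_i$ to $s_i$. Add to each entering or leaving arc the label of the stem segment between that arc and $s_i$. Packings in the contracted digraph then lift to packings with the same label, and Lemma 11 applies. ∎

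## 6. Proof of Theorem 3

We regard submodular functions as taking the value $+\infty$ outside their ring family. Call a set $Y$ *negative* if $g(Y)<0$.

**Proposition 12.** There is a constant $d(G)$ with the following property. Let $g$ be submodular on $N$ with $g(\emptyset)=0$, and let $\gamma:N\to G$. If every negative set $Y$ has $\gamma(Y)\ne0$, then at most $d(G)$ elements meet all negative sets.

Apply this to $Y\mapsto F(X^*\setminus Y)-F(X^*)$ on $X^*$, and to $Y\mapsto F(X^*\cup Y)-F(X^*)$ on its complement. This gives (3), so Enum($d(G)$) proves Theorem 3.

*Proof.* We use induction on $m$. For $m=1$ there are no negative sets. Otherwise, let $d_0$ be the maximum of $d(H)$ over the proper subgroups $H$, and let $q$ be the number of these subgroups.

For $U\subseteq N$, let $\tau(U)$ be the least size of a set meeting all negative subsets of $U$. Put $R(U)=-\min_{Y\subseteq U}g(Y)$. Assuming that $\tau(N)$ is sufficiently large in terms of $G$, we construct a negative set of residue zero.

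**Step 1: cells.** Let $\mathcal F$ be the family of subsets of a given set on which $g$ is below some threshold, strictly or weakly. If $Y,Y'\in\mathcal F$, then $Y\cap Y'$ or $Y\cup Y'$ lies in $\mathcal F$. Since $\mathbf 1_{Y\cap Y'}=\mathbf 1_Y+\mathbf 1_{Y'}-\mathbf 1_{Y\cup Y'}$, the integer span of the indicators of $\mathcal F$ is closed under products. It therefore contains the indicator of every *cell* of $\mathcal F$. A cell is a class of elements of $\bigcup\mathcal F$ that lie in the same members of $\mathcal F$.

It follows that if $\tau(U)>d_0$ and $H$ is a proper subgroup, then some negative $D\subseteq U$ has $\gamma(D)\notin H$. Otherwise every cell of the negative subsets of $U$ would have residue in $H$. Put each cell's residue on one of its elements, and give all other elements residue zero. This is an $H$-valued labelling with the same residues on negative sets, contradicting the induction hypothesis.

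**Step 2: decreasing $R$.** We claim that if $R=R(U)>0$, then $R(U-a)\le(1-1/m)R$ for some $a$.

Intersecting a subset of $U$ with a minimizer of $g$ over $U$ does not increase $g$. So we may assume $g(U)=-R$. Let $K_a$ be the least minimizer over the subsets of $U-a$. By submodularity, $b\notin K_a$ implies $K_a\subseteq K_b$. Hence the sets $U\setminus K_a$ are the principal down-sets of a preorder on $U$.

Take a minimal down-set $X$ with $\gamma(X)=\gamma(U)\ne0$. By the zero-sum principle, it has fewer than $m$ maximal classes. Thus $U\setminus X=K_{a_1}\cap\dots\cap K_{a_j}$ with $1\le j<m$. This set has residue zero, so it is not negative. The function $g+R$ is nonnegative and submodular on subsets of $U$, so

$$R\le g(U\setminus X)+R\le\sum_{i=1}^j\big(R-R(U-a_i)\big).$$

The claim follows.

Set $s=2mq$. Delete from $N$ a set of at most $s$ elements that makes $R$ as small as possible. Then apply the claim $\lceil m\ln(5s^3)\rceil$ times. After scaling $g$, we obtain a set $U$, with $\tau(U)$ still large, such that

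$$R(U)=1,\qquad R(N\setminus P)\ge5s^3\quad\text{whenever }|P|\le s.\tag{7}$$

On subsets of $U$, put $h=g+1\ge0$. Then $h(Y\cap Y')\le h(Y)+h(Y')$, and negative sets have $h<1$.

**Step 3: witnesses.** Let $D\subseteq U$ be negative with $\gamma(D)\notin H$. As $\theta\ge1$ increases, the cells of $\{Y\subseteq D:h(Y)\le\theta\}$ form successively finer partitions of $D$. So there is an element of $D$ whose cell has residue outside $H$ for every $\theta\ge1$. Call it an *$H$-witness*, with *carrier* $D$.

Write $b\preceq a$ if every negative subset of $U$ that contains $b$ also contains $a$. We claim that there are pairwise incomparable witnesses $a_1,\dots,a_s$, with $2m$ of them for each proper subgroup.

Choose witnesses in many rounds, one for each $H$ in each round. By Step 1, some $H$-witness lies in a negative set that avoids all earlier choices. Choose a $\preceq$-maximal $H$-witness above it, and call the choice in round $i$ $a_{i,H}$. No choice is below an earlier one.

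By Ramsey's theorem, there are $s$ rounds for which the relation

$$H\to H'\iff a_{i,H}\preceq a_{j,H'}$$

is the same for all $i<j$. This relation is transitive, and it is irreflexive by maximality. Order the subgroups so that $H'$ precedes $H$ whenever $H\to H'$. In that order, assign $2m$ consecutive rounds to each subgroup, and take that subgroup's witness from each of them. This proves the claim.

**Step 4: independent changes of residue.** Let $a_i$ have subgroup $H_i$ and carrier $D_i$. For each $j\ne i$, some negative subset of $U$ contains $a_i$ but not $a_j$. Intersect these sets with $D_i$ to get $E_i$. Then $E_i$ contains $a_i$ and no other $a_j$, and $h(E_i)\le s$.

Let $K$ minimize $g$ among the subsets of $N$ that avoid all the $a_i$. By (7), $g(K)\le-5s^3$. Put $t_i=h(K\cap E_i)$. Let $J$ contain, for each subgroup, the $m$ of its $2m$ indices with the smallest $t_i$. Then

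$$\sum_{i\in J}t_i\le\sum_{i\notin J}t_i.\tag{8}$$

Fix $i\in J$. The family $\{Y\subseteq D_i:h(Y)\le t_i+2s\}$ contains $E_i$, $K\cap E_i$, and every $E_i\cap E_j$. So its cell containing $a_i$ lies inside

$$Q_i=E_i\setminus\Big(K\cup\bigcup_{j\ne i}E_j\Big).$$

This cell has residue outside $H_i$. By Step 1, its indicator is an integer combination of indicators of members of the family. Multiplying by $\mathbf 1_{Q_i}$ shows that some member $Y$ has $\gamma(Y\cap Q_i)\notin H_i$. Put $Y_i=Y\cap E_i$, so that $h(Y_i)\le t_i+3s$. Define

$$B=K\cup\bigcup_{j\notin J}E_j\cup\bigcup_{i<j}(E_i\cap E_j).$$

The sets $Y_i\setminus B=Y_i\cap Q_i$, for $i\in J$, are disjoint and have residues outside $H_i$.

The subset sums of these residues cover $G$. Indeed, a nonempty proper subset of $G$ has a proper stabilizer $H$, and taking its union with its translate by an element outside $H$ enlarges it. At most $m-1$ enlargements are needed, and $m$ residues are available for each $H$. Hence some $J_0\subseteq J$ makes

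$$Z=B\cup\bigcup_{i\in J_0}Y_i$$

have residue zero.

**Step 5: $Z$ is negative.** Build $Z$ from $K$ by adding the sets $E_j$, $E_i\cap E_j$ and $Y_i$ in its definition, one at a time. Each $a_i$ lies in at most one added set. So when $X$ is added to the current set $Z'$, the set $K\cup(X\cap Z')$ avoids all the $a_i$, and its value is at least $g(K)$. Submodularity gives

$$g(Z'\cup X)-g(Z')\le g(K\cup X)-g(K)\le h(X)-h(K\cap X).$$

Summing these inequalities and using (8),

$$g(Z)\le-5s^3+\sum_{j\notin J}(s-t_j)+2s\binom s2+\sum_{i\in J}(t_i+3s)\le-4s^3+3s^2<0.$$

So $Z$ is a negative set of residue zero, a contradiction. ∎

## References

- [AF] M. Aprile, S. Fiorini. Regular matroids have polynomial extension complexity. *Math. Oper. Res.* 47 (2022).
- [AFJ+] M. Aprile, S. Fiorini, G. Joret, S. Kober, M. Seweryn, S. Weltge, Y. Yuditsky. Integer programs with nearly totally unimodular matrices: the cographic case. SODA 2025; arXiv:2407.09477.
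- [APS] A. Alekseev, M. Podkopaeva, A. Szenes. The Horn problem and planar networks. *Adv. Math.* 318 (2017).
- [AWZ] S. Artmann, R. Weismantel, R. Zenklusen. A strongly polynomial algorithm for bimodular integer linear programming. STOC 2017.
- [BBR] D. Barrington, R. Beigel, S. Rudich. Representing Boolean functions as polynomials modulo composite numbers. *Comput. Complexity* 4 (1994).
- [BGG] J. Brakensiek, S. Gopi, V. Guruswami. CSPs with global modular constraints: algorithms and hardness via polynomial representations. STOC 2019.
- [CGM] P. Camerini, G. Galbiati, F. Maffioli. Random pseudo-polynomial algorithms for exact matroid problems. *J. Algorithms* 13 (1992).
- [DK] M. Dinitz, G. Kortsarz. Matroid secretary for regular and decomposable matroids. *SIAM J. Comput.* 43 (2014).
- [Du] Y. Du. Bipartite exact matching in P. arXiv:2604.01571.
- [FGH+] S. Fiorini, J. P. Gollin, T. Huynh, S. Keil, O. Kwon, S. Oum, R. Sharma, S. Weltge. Combinatorial optimization with bounded subdeterminants. arXiv:2611.13065.
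- [FJWY] S. Fiorini, G. Joret, S. Weltge, Y. Yuditsky. Integer programs with bounded subdeterminants and two nonzeros per row. FOCS 2021.
- [GKC+] D. Gribanov, T. Khayaleyev, M. Cherniavskii, M. Klimenko, D. Malyshev, S. Moiseev. Algorithms for standard-form ILP problems via Komlós' discrepancy setting. arXiv:2604.09806.
- [GR] M. Goemans, V. S. Ramakrishnan. Minimizing submodular functions over families of sets. *Combinatorica* 15 (1995).
- [KK] N. Kakimura, K. Kawarabayashi. Packing directed circuits through prescribed vertices bounded fractionally. *SIAM J. Discrete Math.* 26 (2012).
- [KKKK] K. Kawarabayashi, D. Král', M. Krčál, S. Kreutzer. Packing directed cycles through a specified vertex set. SODA 2013.
- [Mur] K. Murota. *Discrete Convex Analysis.* SIAM, 2003.
- [NNSZ] M. Nägele, C. Nöbel, R. Santiago, R. Zenklusen. Advances on strictly Δ-modular IPs. *Math. Program.* 210 (2025); arXiv:2302.07029.
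- [NSaZ] M. Nägele, R. Santiago, R. Zenklusen. Congruency-constrained TU problems beyond the bimodular case. SODA 2022.
- [NSuZ] M. Nägele, B. Sudakov, R. Zenklusen. Submodular minimization under congruency constraints. *Combinatorica* 39 (2019).
- [NZ] M. Nägele, R. Zenklusen. A new contraction technique with applications to congruency-constrained cuts. *Math. Program.* 183 (2020).
- [Sch1] A. Schrijver. *Theory of Linear and Integer Programming.* Wiley, 1986.
- [Sch2] A. Schrijver. *Combinatorial Optimization.* Springer, 2003.
- [Sey] P. Seymour. Decomposition of regular matroids. *J. Combin. Theory Ser. B* 28 (1980).
- [She] V. Shevchenko. *Qualitative Topics in Integer Linear Programming.* AMS, 1997.
- [Tru] K. Truemper. A decomposition theory for matroids V: testing of matrix total unimodularity. *J. Combin. Theory Ser. B* 49 (1990).
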